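\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\jm}{\langle m\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Chaotic billiards with eigenfunctions of maximal size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In two dimensions a normalized eigenfunction of frequency $\lambda$ is at most of size $\lambda^{1/2}$, and on a chaotic billiard table it is expected to be far smaller. We prove that the maximal size is attained on almost every truncated disc, one of the ergodic tables of Bunimovich, and on almost every asymmetric lemon. The eigenfunctions responsible are given by an explicit formula, up to $o(1)$ in $L^2$. All of their mass lies on the diameters which miss the cut.
\end{abstract}

\maketitle

How much of a standing wave can gather at one point? For a plane region $\Omega$ the question is about solutions of
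\[ -\Delta u=\lambda^2u\,,\qquad u|_{\partial\Omega}=0\,,\qquad \int_\Omega|u|^2\,dxdy=1\,. \]
At interior points $|u|\le C\lambda^{1/2}$, by the estimate of Avakumovi\'c, Levitan and H\"ormander \cite{Ho}. The radial modes of a disc reach this size at the centre, because the circle sends every ray from the centre straight back.

A chaotic table scatters rays, and one expects it to scatter waves as well. Berry's random wave model \cite{Be} predicts a maximum of order $\sqrt{\log\lambda}$; see \cite{Z2} for a discussion and \cite{ABST} for numerical tests on billiards. Sogge and Zelditch \cite{SZ} posed the problem of deciding which geometries have \emph{maximal eigenfunction growth}, that is, a sequence of eigenfunctions of size $\lambda^{1/2}$. They showed that a closed manifold with this property has a point with a positive measure of geodesic loops, and that this condition is not sufficient. With Toth \cite{STZ} they proved that ergodicity rules out maximal growth on closed analytic surfaces. As far as we know, it has remained open whether ergodicity rules it out for billiards. We show that it does not, on a very simple table.

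Let $D$ be the unit disc, with polar coordinates $(r,\theta)$. Fix $a\in(0,\infty]$ and put $\rho=|(x+a,y)|-a$, with $\rho=x$ when $a=\infty$. Our tables are
\[ \Omega_t=D\cap\{\rho<t\}\,,\qquad 0<t<1\,. \]
The \emph{wall} $D\cap\{\rho=t\}$ meets the unit circle at the angles $\pm\theta_t$, where $\cos\theta_t=t-(1-t^2)/2a$. We allow only those $t$ for which $\theta_t<\pi/2$, so that more than half of the circle remains. The diameters which miss the wall then fill two opposite sectors of angle
\[ \alpha_t=\pi-2\theta_t\,. \]
For $a=\infty$ every $t\in(0,1)$ is allowed and $\Omega_t$ is a disc cut by a chord. Its billiard is hyperbolic, ergodic and mixing by the work of Bunimovich \cite{Bu},\cite{CM}, and its eigenfunctions were studied numerically in \cite{RR}. For $a<\infty$ we get the asymmetric lemons with a major arc. In suitable ranges of the parameters they are hyperbolic \cite{BZZ} and ergodic \cite{FH}.

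\medskip
\noindent{\bf Theorem.} {\em For every $a$ and almost every allowed $t$, the table $\Omega_t$ has a sequence of normalized eigenfunctions with frequencies $\lambda\to\infty$ and
\[ |u(0)|=\big(2\pi^{-3/2}\alpha_t^{1/2}+o(1)\big)\lambda^{1/2}\,. \]}

The same functions satisfy $\|u\|_{L^p}\ge c\lambda^{1/2-2/p}$, which for $p\ge6$ is the order of Sogge's universal bounds \cite{So}. Their mass outside the two sectors tends to zero, so quantum unique ergodicity fails. They are exceptional: on an ergodic table a density one subsequence of eigenfunctions equidistributes \cite{ZZ}.

The closest earlier result is Hassell's theorem \cite{Ha} that almost every stadium fails to be quantum uniquely ergodic; see also the recent papers of Li and Liu \cite{LL} and of Li and Zworski \cite{LZ}. That line of work concerns bouncing ball modes between parallel walls, whose model states are bounded. We use Hassell's idea of moving a wall, and Zelditch's observation \cite{Z1} that a quasimode says something about true modes once the number of nearby eigenvalues is controlled. Hassell bounds that number under the assumption of equidistribution, which is enough for a contradiction but does not identify an eigenfunction. We need an unconditional bound, in windows of shrinking width.

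It comes from Proposition 1 below, an estimate of Wegner type \cite{We} for a moving Dirichlet wall. The proof gives $t$ an imaginary part, as in the theory of spectral averaging (see \cite{CHM}). We then cut the eigenfunction off near the wall, treat the commutator as a source in $H^{-1}$, and separate variables. Burq and Zworski \cite{BZ} did this in a rectangle. In the disc it requires some information on zeros of Bessel functions (Proposition 2) and a supply of test functions (Proposition 3). That the mode should vanish at the edges of the sectors is familiar from Vainshtein's theory of open resonators \cite{Va} and from the superscars of Bogomolny and Schmit \cite{BS}.

\medskip

We fix $a$, an integer $n\ge1$ and a compact interval $T$ of allowed values of $t$. Constants, including those implied by $\lesssim$ and $\asymp$, may depend on these. Inner products are linear in the first variable, and $\jm=1+|m|$. For a large integer $k$ we put, from now on,
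\[ \lambda=(k-\tfrac14)\pi\,,\qquad h=\lambda^{-49/48}\,,\qquad \delta=\lambda^{-1/16}\,, \]
and we divide $T$ into intervals $J=[t_1-w,t_1]$ of equal length $w\asymp\lambda^{-3/8}$.

Near the walls, $\rho$ and $\eta=y/\sin\theta_\rho$ are real analytic coordinates in which $D$ is given by $|\eta|<1$. The pair $(\rho,\theta)$ is also a smooth system of coordinates there. The removed cap satisfies
\begin{equation}\label{cap}
D\cap\{\rho\ge t\}\subset D\cap\{x\ge\cos\theta_t\}\subset\{|\theta|\le\theta_t,\ r\ge\cos\theta_t\}\,.
\end{equation}

Divide each $J$ further into intervals of length between $c_1h/2$ and $c_1h$, where the small constant $c_1$ is chosen in the next proof. For $t\in J$ let $t_0$ be the right end point of the small interval containing $t$. Put $\zeta=\zeta_0((\rho-t_0)/h)$, where $\zeta_0$ is smooth, $0\le\zeta_0\le1$, $\zeta_0=1$ on $(-\infty,-2]$ and $\zeta_0=0$ on $[-1,\infty)$. For $\varphi\in H^1(D)$ define
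\[ B_\varphi(u)=\int\nabla\zeta\cdot(u\nabla\bar\varphi-\bar\varphi\nabla u)\,,\qquad
N_J(\varphi)^2=\int_{D\cap\{t_1-2w<\rho<t_1\}}\big(|\varphi|^2+h^2|\nabla\varphi|^2\big)\,. \]
Let $u_i$ be an orthonormal basis of real Dirichlet eigenfunctions of $\Omega_t$, extended by zero to $D$, with eigenvalues $E_i$. If $\varphi\in H^2(D)$ vanishes on $\partial D\cap\{\rho<t_1\}$, then $\zeta\varphi\in H^1_0(\Omega_t)$, and integration by parts gives
\begin{equation}\label{green}
\langle\zeta u_i,(-\Delta-E_i)\varphi\rangle=B_\varphi(u_i)\,.
\end{equation}

\medskip
\noindent{\bf Proposition 1.} {\em For $\varphi\in H^1(D)$ and any interval $I\subset[0,2\lambda^2]$ with $|I|\ge1/\lambda$,
\[ \frac1{|I|}\int_J\sum_{E_i\in I}|B_\varphi(u_i)|^2dt+\int_J\sum_i\frac{|B_\varphi(u_i)|^2}{E_i}\,dt\ \lesssim\ h^{-1}N_J(\varphi)^2\,. \]}

\begin{proof}
Fix $t_0$, let $\Omega=\Omega_{t_0}$, and call its wall $\Gamma$. Let $L_\ell=\Omega\cap\{\rho>t_0-\ell\}$. A function vanishing on $\Gamma$ satisfies $\|f\|_{L^2(L_\ell)}\lesssim\ell\|\nabla f\|_{L^2(L_\ell)}$ for small $\ell$. Writing $\mathcal E(f)=\int_{L_{2h}}|\nabla f|^2$, we therefore have for $f\in H^1_0(\Omega)$
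\[ |B_\varphi(f)|\le A\,\mathcal E(f)^{1/2}\,,\qquad A^2=Ch^{-2}\int_{L_{2h}}\big(|\varphi|^2+h^2|\nabla\varphi|^2\big)\,. \]
The sum of $hA^2$ over the points $t_0$ is $O(h^{-1}N_J(\varphi)^2)$. So it is enough to bound both integrals, taken over $[t_0-c_1h,t_0]$, by $ChA^2$. Throughout, $0\le E\le2\lambda^2$.

\emph{Solutions near the wall.} Let $\ell\le1/\lambda$, and let $v\in H^1(L_{2\ell})$ solve $(\Delta+E)v=0$ and vanish on $\partial\Omega$. Since $\Omega$ is convex, $v$ is in $H^2$ away from the inner side of the layer \cite[Theorem 3.2.1.2]{Gr}. We claim that for each $\varepsilon>0$ and all large $\lambda$,
\begin{equation}\label{layer}
\int_{L_\ell}|\nabla v|^2\le C_\varepsilon\,\ell\int_\Gamma|\partial_\nu v|^2+\varepsilon\int_{L_{2\ell}}|\nabla v|^2\,.
\end{equation}
Consider the rectangles $P_1=L_\ell\cap\{|\eta-\eta_0|<\ell\}$ and $P_2=L_{2\ell}\cap\{|\eta-\eta_0|<2\ell\}$, where $\eta_0=\pm1$ or $|\eta_0|\le1-2\ell$. Up to a null set we can cover $L_\ell$ by rectangles $P_1$ so that the $P_2$ have bounded overlap. Thus it suffices to prove \eqref{layer} with $P_1$, $\Gamma\cap\overline P_2$, $P_2$ in place of $L_\ell$, $\Gamma$, $L_{2\ell}$.

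If this fails, there is a sequence of solutions with $\lambda\to\infty$ and
\[ \int_{P_2}|\nabla v|^2=1\,,\qquad\int_{P_1}|\nabla v|^2\ge\varepsilon\,,\qquad\ell\int_{\Gamma\cap\overline P_2}|\partial_\nu v|^2\to0\,. \]
Dilation of $(\rho,\eta)$ by $1/\ell$ turns $P_2$ into one of three fixed rectangles. A subsequence converges weakly in $H^1$ and strongly in $L^2$ to a solution of an elliptic equation with constant coefficients, whose Dirichlet and conormal data vanish on one side. Its extension by zero across that side is again a solution, hence analytic, hence zero. Caccioppoli's inequality now gives $\int_{P_1}|\nabla v|^2\to0$, a contradiction.

Let $L=L_{c/\lambda}$, with $c\le1$ so small that $2\lambda^2\|f\|^2\le\frac12\|\nabla f\|^2$ on $H_0^1(L)$. If $v$ is a solution in all of $L$, we can apply \eqref{layer} with $\varepsilon=2^{-192}$ and $\ell=2h,4h,\dots$. There are $\frac1{48}\log_2\lambda-O(1)$ steps, and they give
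\begin{equation}\label{iter}
\mathcal E(v)\lesssim h\int_\Gamma|\partial_\nu v|^2+\lambda^{-4}\int_L|\nabla v|^2\,.
\end{equation}

\emph{Complex positions of the wall.} Take $\chi_0$ smooth, zero on $(-\infty,-1]$ and one near $0$. For real $s$ with $|s|/h$ small, the map
\[ (\rho,\eta)\mapsto\big(\rho+s\chi_0((\rho-t_0)/h),\eta\big) \]
takes $\Omega$ onto $\Omega_{t_0+s}$. It is the identity outside $L_h$, so it does not change $B_\varphi$. Let $Q_{s,z}$ be the pull-back to $H^1_0(\Omega)$ of the form $\int(\nabla v\cdot\nabla\bar f-zv\bar f)$. Its coefficients, including the Jacobian, extend holomorphically to $|s|\le ch$. They differ from those at $s=0$ by $O(|s|/h)$, and only on $L_h$. Since $\lambda h\le1$, Cauchy's estimates give, after decreasing $c$,
\begin{equation}\label{cauchy}
|\partial_s^pQ_{s,z}(v,f)|\lesssim h^{-p}\mathcal E(v)^{1/2}\mathcal E(f)^{1/2}\,,\qquad p=1,2\,,\quad|z|\le3\lambda^2\,.
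\end{equation}
Let $Q'=\partial_sQ_{s,E}|_{s=0}$, and let $X$ be the velocity field of the deformation at $s=0$. It is tangent to the circle, and $X\cdot\nu=1$ on $\Gamma$. For $v$ as in \eqref{iter}, Rellich's identity reads
\begin{equation}\label{rellich}
Q'(v,v)=\int(\operatorname{div}X)(|\nabla v|^2-E|v|^2)-2\Re\big(DX\,\nabla v\cdot\nabla\bar v\big)=-\int_\Gamma|\partial_\nu v|^2\,.
\end{equation}

Now let $z=E+i/\lambda$, $|s|\le2c_1h$, $\tau=\Im s\ge0$, and suppose that $v\in H^1_0(\Omega)$ solves
\begin{equation}\label{prob}
Q_{s,z}(v,f)=\overline{B_\varphi(f)}\quad\text{for all }f\in H^1_0(\Omega)\,.
\end{equation}
Taking $f=v$ and real parts gives $\|\nabla v\|^2\lesssim\lambda^2\|v\|^2+A^2$. Let $v_1\in H^1_0(L)$ solve $(\Delta+E)v_1=(\Delta+E)v$ in $L$. By \eqref{cauchy}, \eqref{prob} and the choice of $L$,
\[ \|\nabla v_1\|^2\lesssim A^2+c_1^2\,\mathcal E(v)+\lambda^{-4}\|v\|^2\,, \]
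with a constant independent of $c_1$. Apply \eqref{iter} and \eqref{rellich} to $v-v_1$, and estimate the terms containing $v_1$ by \eqref{cauchy}. For small $c_1$ we obtain
\[ -hQ'(v,v)\ge c\,\mathcal E(v)-CA^2-C\lambda^{-2}\|v\|^2\,. \]
Since $Q_{s,E}(v,v)$ is real for real $s$, \eqref{cauchy} also shows that
\[ \Im Q_{s,E}(v,v)=\tau Q'(v,v)+O\big(c_1\tau h^{-1}\mathcal E(v)\big)\,. \]
The term $i/\lambda$ contributes at least $\|v\|^2/2\lambda$ to $-\Im Q_{s,z}(v,v)$. So if $c_1$ is fixed small enough and $\lambda$ is large,
\begin{equation}\label{pos}
\Im B_\varphi(v)=-\Im Q_{s,z}(v,v)\ge\frac\tau h\big(c\,\mathcal E(v)-CA^2\big)+\frac{\|v\|^2}{4\lambda}\,.
\end{equation}

\emph{Averaging.} With $\varphi=0$, \eqref{pos} gives uniqueness in \eqref{prob}. The form is a compact perturbation of a coercive one, so \eqref{prob} is uniquely solvable, and $G(s)=B_\varphi(v)$ is holomorphic near the closed half disc $|s|\le2c_1h$, $\Im s\ge0$. By \eqref{pos} the harmonic function $\Im G+CA^2$ is nonnegative there. At $s=ic_1h$, \eqref{pos} and $|G|\le A\,\mathcal E(v)^{1/2}$ give $|G|\lesssim A^2$. The harmonic measure of the half disc, seen from this point, has density at least $c/h$ on $[-c_1h,0]$. Hence
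\[ \int_{-c_1h}^0\Im G(s)\,ds\lesssim hA^2\,. \]
For real $s$ we have $G(s)=\sum_i|B_\varphi(u_i)|^2/(E_i-z)$, with the eigenfunctions of $\Omega_{t_0+s}$. Thus $\Im G\ge\frac\lambda2\sum_{|E_i-E|\le1/\lambda}|B_\varphi(u_i)|^2$. Covering $I$ by $O(\lambda|I|)$ such windows bounds the first integral. The second follows from Bessel's inequality for the system $u_i/\sqrt{E_i}$ in $H^1_0$, which gives $\sum_i|B_\varphi(u_i)|^2/E_i\lesssim A^2$.
\end{proof}

We turn to the full disc. Its normalized Dirichlet eigenfunctions, which we call \emph{modes}, are
\[ e=\frac{J_{|m|}(jr)}{\sqrt\pi\,J_{|m|}'(j)}\,e^{im\theta}\,,\qquad\partial_re|_{r=1}=\frac j{\sqrt\pi}\,e^{im\theta}\,. \]
Here $m=m(e)\in\ZZ$, and $j=j(e)$ is one of the positive zeros $j_{|m|,1}<j_{|m|,2}<\cdots$ of $J_{|m|}$.

Fix a polar rectangle $\omega=\{r_\omega<r<1,\ |\theta|<\theta_\omega\}$ whose closure lies in $\{\rho>\max T\}$, and an integer $K>2\pi/\theta_\omega$. Rellich's identity with a radial field supported near the circle, followed by Caccioppoli's inequality, gives
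\[ 2j^2=\int_{\partial D}|\partial_re|^2\lesssim j^2\int_{r>r_\omega}|e|^2\,. \]
Ingham's inequality \cite{In} states that $\sum|b_m|^2\lesssim\int_{-\theta_\omega}^{\theta_\omega}|\sum b_me^{im\theta}|^2d\theta$ when the frequencies $m$ are more than $K$ apart. Applying it for each $r$, we get
\begin{equation}\label{ingham}
\|f\|_{L^2(D)}\lesssim\|f\|_{L^2(\omega)}
\end{equation}
for every combination $f$ of modes whose numbers $m(e)$ are more than $K$ apart. (The general theory of such estimates on the disc is due to Anantharaman, L\'eautaud and Maci\`a \cite{ALM}.)

Call a mode $e$ \emph{isolated} if $|j(e)-\lambda|\le1$ and every other mode $e'$ with $|m(e')-m(e)|\le K$ has $|j(e')-\lambda|>|j(e)-\lambda|$. Then \eqref{ingham} applies to combinations of isolated modes. Call $k$ \emph{admissible} if
\[ \dist\Big(q\big((k-\tfrac14)\sin\tfrac{\pi p}q+\tfrac14\big),\ZZ\Big)\ge\frac1{\log k} \]
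for all reduced fractions $0<p/q<1/2$ with $q\le K$. This keeps the short inscribed polygons from resonating at the same frequency as the diameters. By Niven's theorem \cite[Corollary 3.12]{Ni} the sine is irrational unless $p/q=1/6$, and in that case the distance is $1/4$. By Weyl's equidistribution theorem the admissible $k$ therefore have density one.

\medskip
\noindent{\bf Proposition 2.} {\em Let $k$ be large.

{\rm(i)} For $|m|\le\lambda^{2/5}$ there is no mode with $m(e)=m$ and $|j(e)-\lambda|\le1$ if $m$ is odd, and exactly one if $m$ is even. Call it $e_m$, and its frequency $j_m$. Then
\begin{equation}\label{jm}
j_m^2=\lambda^2+\tfrac14-m^2+O(\jm^4\lambda^{-2})\,.
\end{equation}
With $R(r)=(\pi r)^{-1/2}\sin\lambda(r-1)$ and any fixed $r_0>0$, we have for $r_0\le r\le1$
\begin{equation}\label{shape}
|e_m-Re^{im\theta}|+\lambda^{-1}|\nabla(e_m-Re^{im\theta})|\lesssim\jm^2/\lambda\,.
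\end{equation}

{\rm(ii)} Let $\mathcal L$ be the set of even $m$ with $|m|\le\lambda^{1/3}$. Let $\mathcal G$ be the set of modes which are neither isolated nor of the form $e_m$, $m\in\mathcal L$. If $k$ is admissible, then
\[ \sum_{e\in\mathcal G}\big(j(e)^2-\lambda^2\big)^{-2}\lesssim\lambda^{-1}\log^2\lambda\,. \]}

\begin{proof}
By symmetry we can take $m\ge0$. With $\beta=m^2-\frac14$, the function $Y=\sqrt{\pi x/2}\,J_m(x)$ solves $Y''+(1-\beta/x^2)Y=0$. Fix $\sigma>0$. For large $x$ and $m\le(1-\sigma)x$, the Liouville--Green approximation on $[x,\infty)$ \cite[Chapter 6, Theorem 2.2]{Ol} gives
\begin{equation}\label{lg}
\begin{gathered}
(1-\beta/x^2)^{1/4}Y=\cos\Theta+O(\jm^2x^{-3})\,,\\
(1-\beta/x^2)^{-1/4}Y'=-\sin\Theta+O(\jm^2x^{-3})\,,\\
\Theta=\Theta_m(x)=x-\frac{m\pi}2-\frac\pi4+\int_x^\infty\Big(1-\sqrt{1-\beta/\xi^2}\Big)d\xi\,.
\end{gathered}
\end{equation}

(i) For $m\le\lambda^{2/5}$ and $x\asymp\lambda$ we have
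\[ \Theta=\Big(k-\frac{m+1}2\Big)\pi+x-\lambda+\frac\beta{2x}+O(\jm^4\lambda^{-3})\,. \]
With \eqref{lg} this gives the number of zeros in $[\lambda-1,\lambda+1]$, and shows that $j_m+\beta/2j_m=\lambda+O(\jm^4\lambda^{-3})$. Squaring gives \eqref{jm}. Finally $e_m=(\pi r)^{-1/2}e^{im\theta}Y(j_mr)/Y'(j_m)$ and $\Theta(j_mr)-\Theta(j_m)=\lambda(r-1)+O(\jm^2/\lambda)$, so \eqref{lg} gives \eqref{shape}.

(ii) We recall three classical facts \cite[Chapter 15]{Wa}. The positive zeros of $J_m$ exceed $\max(m,2)$ and are at least $3$ apart. For $m\ge1$, by Sturm's comparison theorem, those below $x$ are at least $\pi(1-\beta/x^2)^{-1/2}$ apart. And the zero $j=j_{\nu,l}$ satisfies Watson's formula
\[ \frac{dj}{d\nu}=2j\int_0^\infty K_0(2j\sinh\xi)\,e^{-2\nu\xi}d\xi\,. \]
Since $K_0$ is positive and decreasing, with integral $\pi/2$, this shows that $c_2\le dj/d\nu\le\pi/2$ for $\nu\ge0$, with an absolute constant $c_2>0$.

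Let $c_0<\frac12\min(1,c_2)$ be a small constant. There are $O(1+x)$ modes with $j\in[x,x+1]$, so those with $|j-\lambda|>c_0$ contribute $O(1/\lambda)$ to the sum. Consider now $e\in\mathcal G$ with $d=|j-\lambda|\le c_0$. It is determined by $m$, and $m>\lambda^{1/3}$ by (i). As $e$ is not isolated, there is another mode with $0<|m'-m|\le K$ and $|j'-\lambda|\le d$.

We first check that these two modes are not close to glancing. Write their frequencies as $j_{m_-,l_-}$ and $j_{m_+,l_+}$, with $m_-<m_+$. Since $2c_0<c_2$ we must have $l_+<l_-$. Hence
\[ j_{m_-,l_--1}\ge j_{m_+,l_+}-\pi K/2\ge j_{m_-,l_-}-\pi K\,. \]
Sturm's bound then gives $m,m'\le(1-2\sigma)\lambda$, with $\sigma>0$ depending only on $K$.

We can thus use \eqref{lg}. Put
\[ \psi(m)=\sqrt{\lambda^2-m^2}-m\arccos(m/\lambda)+\pi/4=\Theta_m(\lambda)+\pi/2+O(1/\lambda)\,. \]
Both $\psi(m)$ and $\psi(m')$ lie within $O(d+1/\lambda)$ of $\pi\ZZ$. Since $\psi'(m)=-\arccos(m/\lambda)$ and $\psi''\asymp1/\lambda$, subtraction shows that
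\[ \arccos(m/\lambda)=\pi p/q+O(d+1/\lambda) \]
for a reduced fraction with $q\le K$. If $c_0$ is small, then $0<p/q\le1/2$. Set
\[ m_*=\lambda\cos\frac{\pi p}q\,,\quad\Lambda(m)=q\psi(m)+\pi pm\,,\quad Z(m)=|m-m_*|+\lambda\dist(\Lambda(m),\pi\ZZ)\,. \]
We have shown that $Z(m)\lesssim\lambda d+1$. It remains to prove, for each of the finitely many fractions, that
\begin{equation}\label{Z}
\sum_{\lambda^{1/3}<m\le(1-2\sigma)\lambda}Z(m)^{-2}\lesssim\lambda^{-1}\log^2\lambda\,.
\end{equation}
Indeed, every $Z(m)$ is then large, and so $|j^2-\lambda^2|\ge\lambda d\gtrsim Z(m)$.

We have $\Lambda(m_*)=q(\lambda\sin(\pi p/q)+\pi/4)$, $\Lambda'(m_*)=0$ and $\Lambda''\asymp1/\lambda$. Suppose first that $|m-m_*|\le\lambda^{1/2}/\log\lambda$. If $p/q<1/2$, admissibility gives $Z(m)\gtrsim\lambda/\log\lambda$. If $p/q=1/2$, then $m_*=0$ and $\Lambda(0)=2\pi k$, so $Z(m)\gtrsim m^2$. In both cases these terms contribute $O(1/\lambda)$.

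Now take a dyadic block $H<\pm(m-m_*)\le2H$, with $H\ge\lambda^{1/2}/\log\lambda$. On it $\Lambda$ is monotone, its steps are $\asymp H/\lambda$, and its total variation is $O(H^2/\lambda)$. So for $N\ge1$ the block contains $O(N(1+H^2/\lambda))$ integers with $Z(m)\le NH$. As $Z(m)\ge H$, the block contributes $O(H^{-2}+\lambda^{-1})$. Summing over the blocks gives \eqref{Z}.
\end{proof}

The modes $e_m$, $m\in\mathcal L$, are the ones which travel along the diameters. By \eqref{jm} they are governed by the operator $\partial_\theta^2$, and the next statement shows that the wall imposes Dirichlet conditions on it. For $J=[t_1-w,t_1]$ write $\theta_1=\theta_{t_1}$, $\alpha=\alpha_{t_1}$, and
\[ \mu=(n\pi/\alpha)^2\,,\qquad E_*=\lambda^2+\tfrac14-\mu\,,\qquad f_*(\theta)=\sqrt{2\pi/\alpha}\,\sin\big(\sqrt\mu\,(\theta-\theta_1)\big)\,. \]
Let $\chi\in C_c^\infty((\theta_1-w,\pi-\theta_1+w))$ be real and equal to one on $[\theta_1,\pi-\theta_1]$, with $\chi^{(l)}=O(w^{-l})$. Let $F_*$ be the $\pi$-periodic extension of $\chi f_*$. For a $\pi$-periodic $F=\sum\widehat F(m)e^{im\theta}$ we write $\|F\|^2=\sum|\widehat F(m)|^2$ and
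\[ \Phi[F]=\sum_{m\text{ even},\ |m|\le\lambda^{2/5}}\widehat F(m)\,e_m\,,\qquad U_*=\Phi[F_*]\,. \]
Finally let $b_m=\frac1\pi\int_{\theta_1}^{\pi-\theta_1}e^{im\theta}f_*\,d\theta$. Integrating by parts twice gives $|b_m|+|\widehat F_*(m)|\lesssim\jm^{-2}$. Since $F_*=O(w)$ on the two transition intervals, Parseval's identity then gives
\begin{equation}\label{low}
\Big\|U_*-\sum_{m\in\mathcal L}\bar b_me_m\Big\|^2\lesssim w^3+\lambda^{-1}\,.
\end{equation}

\medskip
\noindent{\bf Proposition 3.} {\em There are functions $\varphi_*$ and $\varphi_m$, $m\in\mathcal L$, in $H^2(D)$, which vanish on $\partial D\cap\{\rho<t_1\}$ and satisfy, with errors measured in $L^2(D)$,
\begin{gather*}
(-\Delta-E_*)\varphi_*=O(\lambda^{-1})\,,\qquad(-\Delta-E_*)\varphi_m=e_m-b_mU_*+O(\lambda^{-1})\,,\\
\|\varphi_*-U_*\|=o(1)\,,\qquad\|\varphi_m\|\lesssim\jm^{-1}\,,\qquad N_J(\varphi_*)^2+\sum_{m\in\mathcal L}N_J(\varphi_m)^2\lesssim w^4\,.
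\end{gather*}}

\begin{proof}
For $m\in\mathcal L$ let
\[ f_m(\theta)=\mu^{-1/2}\int_{\theta_1}^\theta\sin\big(\sqrt\mu\,(\theta-\xi)\big)\big(e^{im\xi}-b_mf_*(\xi)\big)d\xi\,. \]
It vanishes at $\theta_1$ and, by the choice of $b_m$, at $\pi-\theta_1$. One integration by parts gives $|f_m|+|f_m'|\lesssim\jm^{-1}$. Let $F_m$ be the $\pi$-periodic extension of $\chi f_m$, and put
\[ \kappa_*=-F_*''-\mu F_*\,,\qquad\kappa_m=e^{im\theta}-b_mF_*-F_m''-\mu F_m\,. \]
Let $(F,\kappa,A)$ stand for either $(F_*,\kappa_*,1)$ or $(F_m,\kappa_m,\jm^{-1})$. Then $\kappa$ is smooth and $\pi$-periodic, it vanishes on $[\theta_1,\pi-\theta_1]$, and
\[ \|F\|\lesssim A\,,\qquad\|F\|_{H^2}+\|\kappa\|\lesssim1+Aw^{-1/2}\,. \]
The $l$-th derivatives of $F$ and $\kappa$ are $O(w^{-l-2})$. Since $2/5>3/8$, their Fourier tails beyond $\lambda^{2/5}$ are $O(\lambda^{-\infty})$ in every Sobolev norm. By \eqref{jm}, and because $\lambda^{4/5-2}w^{-1/2}\lesssim\lambda^{-1}$,
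\begin{equation}\label{PhiF}
(-\Delta-E_*)\Phi[F]=\Phi[F''+\mu F]+O(\lambda^{-1})\,.
\end{equation}

We produce the missing term $\Phi[\kappa]$ from boundary values on the removed arc. In this paragraph $m$ is any integer. Green's formula shows that if $\psi\in H^2(D)$ equals $e^{im\theta}$ on $\partial D$, and $m(e)=m$, then
\[ \langle(-\Delta-E)\psi,e\rangle=(j^2-E)\langle\psi,e\rangle+2\sqrt\pi\,j\,. \]
In particular $H_m=r^{|m|}e^{im\theta}$ has the coefficients $-2\sqrt\pi/j$. For $|m|\le\lambda^{2/5}$ define
\[ \psi_m=-2\sqrt\pi\sum_{m(e)=m,\ |j-\lambda|>1}\frac j{j^2-E_*}\,e\,. \]
The coefficients of $\psi_m-H_m$ are $-2\sqrt\pi E_*/(j(j^2-E_*))$, except for the coefficient $2\sqrt\pi/j_m$ of $e_m$. Hence $\psi_m-H_m\in H^2\cap H^1_0$, and $\|\psi_m\|+\lambda^{-1}\|\nabla\psi_m\|\lesssim1$ because the zeros are separated. Moreover $(-\Delta-E_*)\psi_m$ equals $2\sqrt\pi j_me_m$ for even $m$, and $0$ for odd $m$. Let $g$ be the smooth function on the circle which equals $\kappa$ for $|\theta|\le\theta_1$ and vanishes elsewhere. Then $\widehat g(m)=\widehat\kappa(m)/2$ for even $m$. The function
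\[ \Psi=\frac1{\sqrt\pi\,\lambda}\Big(\sum_{|m|\le\lambda^{2/5}}\widehat g(m)\psi_m+\sum_{|m|>\lambda^{2/5}}\widehat g(m)H_m\Big) \]
equals $g/(\sqrt\pi\lambda)$ on $\partial D$, and the second sum is $O(\lambda^{-\infty})$. As $j_m/\lambda=1+O(\lambda^{4/5-2})$,
\begin{equation}\label{Psi}
(-\Delta-E_*)\Psi=\Phi[\kappa]+O(\lambda^{-1})\,,\qquad\|\Psi\|+\lambda^{-1}\|\nabla\Psi\|\lesssim\lambda^{-1}(1+Aw^{-1/2})\,.
\end{equation}

We take $\varphi=\Phi[F]+\Psi$. By \eqref{PhiF} and \eqref{Psi}, only the bound on $N_J$ remains to be checked. By \eqref{shape} and orthogonality in $\theta$,
\begin{equation}\label{RF}
\|\Phi[F]-RF\|_{L^2(r>r_0)}+\lambda^{-1}\|\nabla(\Phi[F]-RF)\|_{L^2(r>r_0)}\lesssim\lambda^{-1}(1+Aw^{-1/2})\,.
\end{equation}
By \eqref{cap}, the strip in the definition of $N_J$ lies in $\{|\theta|\le\theta_1+Cw,\ r>r_0\}$ for a fixed $r_0$. It meets the support of $F$ in a set of area $O(w^2)$, on which $|F|\lesssim Aw$ and $|F'|\lesssim A$. Therefore
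\[ N_J(\varphi)^2\lesssim A^2w^4+A^2w^{-1}\lambda^{-2}+\lambda^{-2}\,. \]
The sum over all our functions is $O(w^4+\lambda^{-13/8}+\lambda^{-5/3})$, and $w^4\asymp\lambda^{-3/2}$.
\end{proof}

Here is the full statement of our result. Let $S$ be the $\pi$-periodic function equal to $\sin(n\pi(\theta-\theta_t)/\alpha_t)$ on $[\theta_t,\pi-\theta_t]$ and to $0$ on $[-\theta_t,\theta_t]$.

\medskip
\noindent{\bf Theorem${}'$.} {\em Fix $a\in(0,\infty]$. For almost every allowed $t$ and every $n\ge1$ there is a set of integers $k$, of density one, with the following property. For $k$ in this set and $\lambda=(k-\frac14)\pi$, the table $\Omega_t$ has a simple Dirichlet eigenvalue
\[ E=\lambda^2+\tfrac14-(n\pi/\alpha_t)^2+O(\lambda^{-1/16})\,, \]
with a normalized eigenfunction $u$ such that, as $k\to\infty$,
\begin{equation}\label{main}
\Big\|u-\sqrt{\frac2{\alpha_tr}}\,\sin\big(\lambda(1-r)\big)\,S(\theta)\Big\|_{L^2(\Omega_t)}\longrightarrow0\,.
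\end{equation}
If $n$ is odd, then
\[ |u(0)|=\Big(\frac{2\alpha_t^{1/2}}{n\pi^{3/2}}+o(1)\Big)\lambda^{1/2}\,,\qquad\|u\|_{L^p}\ge c\lambda^{1/2-2/p}\,,\quad2\le p\le\infty\,. \]}

The first theorem is the case $n=1$.

\begin{proof}
Let $k$ be large and admissible. We show that, for most $t\in T$, the window $|E-E_*|\le\delta$ contains an eigenvalue, and that each eigenfunction in the window is close to a multiple of $U_*$. Here $E_*$, $U_*$ and the test functions are those of the interval $J$ containing $t$.

First we describe $U_*$. Both $U_*$ and $RF_*$ have norm $1+o(1)$ in $L^2(D)$. They agree up to $o(1)$ on $\{r>r_0\}$ by \eqref{RF}, and $RF_*$ has mass $O(r_0)$ in $\{r<r_0\}$. As $r_0$ is arbitrary,
\begin{equation}\label{U}
\|U_*-RF_*\|=o(1)\,.
\end{equation}
With \eqref{cap} this gives $\|\zeta\varphi_*\|=1+o(1)$. Since $F_*=0$ on $\omega$, \eqref{RF} also gives $\|U_*\|_{L^2(\omega)}\lesssim\lambda^{-1/2}$.

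\emph{The window is not empty.} By \eqref{green},
\[ (E_i-E_*)\langle u_i,\zeta\varphi_*\rangle=\langle u_i,\zeta(-\Delta-E_*)\varphi_*\rangle-B_{\varphi_*}(u_i)\,. \]
Let $V(t)=\sum_{|E_i-E_*|>\delta}|\langle u_i,\zeta\varphi_*\rangle|^2$. By Bessel's inequality the first term on the right contributes $O(\delta^{-2}\lambda^{-2})$ to $V$. For the second term we cover $[0,2\lambda^2]$ by intervals of length $\delta$ and use the first bound of Proposition 1; for $E_i>2\lambda^2$ we use the second bound. Summing over the $O(1/w)$ intervals $J$, we get
\begin{equation}\label{V}
\int_TV(t)\,dt\lesssim\delta^{-2}\lambda^{-2}+\delta^{-1}h^{-1}w^3\lesssim\lambda^{-1/24}\,.
\end{equation}
Whenever $V(t)\le1/2$, the window contains an eigenvalue.

\emph{Eigenfunctions in the window.} Let $u=u_i$ have eigenvalue $E$ with $|E-E_*|\le\delta$. Put $v=\zeta u$ and $\gamma=\langle v,U_*\rangle$. Poincar\'e's inequality near the wall gives $\|u-v\|\lesssim h\lambda$ and $\|\nabla v\|\lesssim\lambda$. Expand $v$ in the modes of the disc:
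\[ v=v_{\mathcal L}+v_{\mathcal G}+v_{\mathcal I}\,, \]
where $v_{\mathcal L}$ contains the $e_m$ with $m\in\mathcal L$, $v_{\mathcal G}$ the modes in $\mathcal G$, and $v_{\mathcal I}$ the remaining ones, which are isolated. Define
\[ W(u)=\sum_{m\in\mathcal L}|B_{\varphi_m}(u)|^2+\sum_{e\in\mathcal G,\ j(e)\le1/h}\frac{|B_e(u)|^2}{(j(e)^2-\lambda^2)^2}\,. \]
By \eqref{green} and Proposition 3,
\[ \langle v,e_m\rangle-\bar b_m\gamma=B_{\varphi_m}(u)+(E-E_*)\langle v,\varphi_m\rangle+O(\lambda^{-1})\,. \]
With \eqref{low} this gives $\|v_{\mathcal L}-\gamma U_*\|^2\lesssim W(u)+\delta^2$.

For $e\in\mathcal G$, \eqref{green} reads $(j^2-E)\langle v,e\rangle=B_e(u)$. Here $E=\lambda^2+O(1)$, while $|j^2-\lambda^2|$ is large by Proposition 2. The modes with $j>1/h$ contribute at most $h^2\|\nabla v\|^2$ to $\|v\|^2$. Hence $\|v_{\mathcal G}\|^2\lesssim W(u)+h^2\lambda^2$.

Since $v=0$ on $\omega$, we have $v_{\mathcal I}=-(v_{\mathcal L}-\gamma U_*)-v_{\mathcal G}-\gamma U_*$ there. So \eqref{ingham} bounds $v_{\mathcal I}$ by the quantities already estimated. Altogether,
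\begin{equation}\label{close}
\|u-\gamma U_*\|^2\lesssim W(u)+\lambda^{-1/24}\,.
\end{equation}
For $j(e)\le1/h$ we have $\sum_JN_J(e)^2\lesssim1$. The three propositions therefore give
\begin{equation}\label{W}
\int_T\sum_{|E_i-E_*|\le\delta}W(u_i)\,dt\lesssim\delta h^{-1}\big(w^3+\lambda^{-1}\log^2\lambda\big)\lesssim\lambda^{-1/24}\log^2\lambda\,.
\end{equation}

\emph{Conclusion.} Outside a set $T_k\subset T$ of measure $O(k^{-1/48}\log^2k)$, the integrands in \eqref{V} and \eqref{W} are at most $\lambda^{-1/48}$. For such $t$ the window contains an eigenvalue, and by \eqref{close} each $u_i$ in it equals $\pm U_*+o(1)$. Two orthonormal functions cannot both have this form, so there is exactly one. Since $|t-t_1|\le w$, we can replace $\alpha$ by $\alpha_t$ in $E_*$, and $F_*$ by $\sqrt{2\pi/\alpha_t}\,S$ in \eqref{U}. This gives the formula for $E$ and, with the right choice of sign, \eqref{main}.

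As $\sum_k|T_k|/k<\infty$, for almost every $t\in T$ the integers $k$ with $t\in T_k$ have a finite sum of reciprocals, and hence density zero. We remove them from the admissible integers. Countably many choices of $T$ and $n$ cover all cases.

Finally let $n$ be odd. The disc $\{r<t\}$ lies in $\Omega_t$, and there the mean of $u$ over circles is $u(0)J_0(\sqrt E\,r)$. Its squared $L^2$ norm on this disc is $(2t+o(1))|u(0)|^2/\lambda$. The mean of $S$ is $2\alpha_t/(n\pi^2)$, so by \eqref{main} the same squared norm tends to $8\alpha_tt/(n^2\pi^3)$. This gives the value of $|u(0)|$. Taking means over circles does not increase $L^p$ norms, and $J_0(\sqrt E\,r)\ge1/2$ for $r\le1/\lambda$, which gives the last inequality.
\end{proof}

We end with two limitations. As in \cite{Ha}, the argument averages over tables. It does not name a single $t$ for which the theorem holds, and we do not know whether it holds for all of them. It also depends on the family of diameters, so it says nothing about the growth of eigenfunctions on dispersing tables or in negative curvature.

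\begin{thebibliography}{99}

\bibitem{ALM} N. Anantharaman, M. L\'eautaud and F. Maci\`a, \emph{Wigner measures and observability for the Schr\"odinger equation on the disk}, Invent. Math. 206 (2016), 485--599.

\bibitem{ABST} R. Aurich, A. B\"acker, R. Schubert and M. Taglieber, \emph{Maximum norms of chaotic quantum eigenstates and random waves}, Physica D 129 (1999), 1--14.

\bibitem{Be} M. V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977), 2083--2091.

\bibitem{BS} E. Bogomolny and C. Schmit, \emph{Structure of wave functions of pseudointegrable billiards}, Phys. Rev. Lett. 92 (2004), 244102.

\bibitem{Bu} L. A. Bunimovich, \emph{On the ergodic properties of nowhere dispersing billiards}, Comm. Math. Phys. 65 (1979), 295--312.

\bibitem{BZZ} L. A. Bunimovich, H.-K. Zhang and P. Zhang, \emph{On another edge of defocusing: hyperbolicity of asymmetric lemon billiards}, Comm. Math. Phys. 341 (2016), 781--803.

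\bibitem{BZ} N. Burq and M. Zworski, \emph{Bouncing ball modes and quantum chaos}, SIAM Review 47 (2005), 43--49.

\bibitem{CM} N. Chernov and R. Markarian, \emph{Chaotic Billiards}, Amer. Math. Soc., 2006.

\bibitem{CHM} J.-M. Combes, P. D. Hislop and E. Mourre, \emph{Spectral averaging, perturbation of singular spectra, and localization}, Trans. Amer. Math. Soc. 348 (1996), 4883--4894.

\bibitem{FH} W. Fan and B. Hasselblatt, \emph{Strictly convex ergodic billiards}, Math. Res. Rep. 7 (2026), 71--79.

\bibitem{Gr} P. Grisvard, \emph{Elliptic Problems in Nonsmooth Domains}, Pitman, 1985.

\bibitem{Ha} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by A. Hassell and L. Hillairet, Ann. of Math. 171 (2010), 605--618.

\bibitem{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968), 193--218.

\bibitem{In} A. E. Ingham, \emph{Some trigonometrical inequalities with applications to the theory of series}, Math. Z. 41 (1936), 367--379.

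\bibitem{LL} H. Li and X. Liu, \emph{Physical-space scarring in generic Bunimovich stadia}, arXiv:2606.02426.

\bibitem{LZ} Z. Li and M. Zworski, \emph{Bouncing-ball modes in ergodic billiards}, arXiv:2609.36501.

\bibitem{Ni} I. Niven, \emph{Irrational Numbers}, Carus Mathematical Monographs 11, 1956.

\bibitem{Ol} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem{RR} S. Ree and L. E. Reichl, \emph{Classical and quantum chaos in a circular billiard with a straight cut}, Phys. Rev. E 60 (1999), 1607--1615.

\bibitem{So} C. D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. 77 (1988), 123--138.

\bibitem{STZ} C. D. Sogge, J. A. Toth and S. Zelditch, \emph{About the blowup of quasimodes on Riemannian manifolds}, J. Geom. Anal. 21 (2011), 150--173.

\bibitem{SZ} C. D. Sogge and S. Zelditch, \emph{Riemannian manifolds with maximal eigenfunction growth}, Duke Math. J. 114 (2002), 387--437.

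\bibitem{Va} L. A. Vainshtein (Weinstein), \emph{Open Resonators and Open Waveguides}, Golem Press, 1969.

\bibitem{Wa} G. N. Watson, \emph{A Treatise on the Theory of Bessel Functions}, 2nd ed., Cambridge University Press, 1944.

\bibitem{We} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981), 9--15.

\bibitem{Z1} S. Zelditch, \emph{Note on quantum unique ergodicity}, Proc. Amer. Math. Soc. 132 (2004), 1869--1872.

\bibitem{Z2} S. Zelditch, \emph{Local and global analysis of eigenfunctions}, arXiv:0903.3420.

\bibitem{ZZ} S. Zelditch and M. Zworski, \emph{Ergodicity of eigenfunctions for ergodic billiards}, Comm. Math. Phys. 175 (1996), 673--682.

\end{thebibliography}
\end{document}
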